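\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Alb}{Alb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
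\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\oX}{\overline{X}}

\begin{document}

\title{Formal lifts without algebraic lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a smooth projective variety over $\overline{\FF}_p$ lifts to a formal scheme in characteristic zero. We ask whether it must also have an algebraic lift, which is the mixed characteristic form of Kodaira's approximation problem. Over $\mathbb{C}$ that problem has a positive answer for surfaces and threefolds. We show that in mixed characteristic the answer is negative for threefolds for every $p$, and for surfaces when $p=2,3$. No smooth proper birational model of our examples lifts, even as an algebraic space. The surfaces move in families, and we determine exactly which members lift algebraically.
\end{abstract}
\maketitle

\section{Introduction}

A smooth projective variety $X$ in characteristic $p$ is usually lifted to characteristic zero in two steps. One first extends $X$ to a formal scheme over a discrete valuation ring. One then extends an ample line bundle, so that Grothendieck's existence theorem applies (see \cite{Illusie}, \cite[\S 11]{Liedtke}). The second step is automatic if $H^2(X,\cO_X)=0$ or if the canonical bundle is ample. For K3 surfaces and abelian varieties it fails for many formal lifts, but by \cite{Deligne} and \cite{NormanOort} it succeeds for a better choice of lift. This leads to the following problem.

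\begin{center}
\emph{If $X$ has a formal lift to characteristic zero, does it have an algebraic lift?}
\end{center}

Its complex counterpart is Kodaira's problem, which asks whether a compact K\"ahler manifold has small deformations that are algebraic. The answer is yes for surfaces, by Kodaira \cite{Kodaira}, and for threefolds, by Lin \cite{Lin}. Voisin \cite{Voisin} gave counterexamples from dimension four on. We show that in mixed characteristic both of the positive results fail. Our algebraic lifts are allowed to be algebraic spaces, over any discrete valuation ring of characteristic zero (see Definition \ref{def:lifts}).

\begin{Main}\label{main:three}
For every prime $p$ there is a smooth projective threefold $X$ over $k=\overline{\FF}_p$ such that:
\begin{itemize}
\item[(a)] $X$ has a formal lift over the Witt vectors $W(k)$, and a smooth projective lift over $W(k)/p^n$ for every $n$;
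\item[(b)] no smooth proper variety birational to $X$ has an algebraic lift to characteristic zero.
\end{itemize}
\end{Main}

Every smooth projective curve lifts, so the least dimension in which the problem can fail is two. In small characteristic it does fail there. The next statement is a consequence of the criterion in Theorem \ref{thm:criterion}.

\begin{Main}\label{main:two}
Let $p\in\{2,3\}$. There is a minimal smooth projective surface $X$ of Kodaira dimension one over $k=\overline{\FF}_p$ which has a formal lift over a finite extension of $W(k)$, while no smooth proper surface birational to $X$ has an algebraic lift to characteristic zero.
\end{Main}

\begin{example}
In characteristic $3$ we construct quasi-elliptic surfaces over the curve $z^2=t^6+t^4+1$, with an invariant $\sigma$ that takes every value in $k$. All of them lift formally. Such a surface lifts algebraically if and only if $\sigma\in\FF_9$ (see Example \ref{ex:three}).
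\end{example}

Many non-liftable varieties are known. Those of Serre \cite{Serre}, Vakil \cite{Vakil} and Partsch \cite{Partsch} have no formal lift. For other examples, such as the Moret-Bailly families of R\"ossler--Schr\"oer \cite{RS}, projective lifts were excluded and the existence of a formal lift was left open. The closest earlier work concerns abelian varieties with extra endomorphisms, which can lift formally but not algebraically together with those endomorphisms (see \cite[Ex.\ 4.1.2]{CCO}). Petrov \cite{Petrov} used this to construct smooth proper formal schemes, of higher dimension, that have projective closed fibre and violate Hodge symmetry. We know of no earlier surface or threefold with a formal lift and no algebraic lift. Theorem \ref{main:two} leaves open the case of surfaces with $p\geq5$ (see Question \ref{q:five}).

Both of our examples are obtained by twisting a liftable Jacobian fibration by a torsor. This is the operation that Kodaira used to find algebraic deformations, and its effect on deformations of elliptic bundles in characteristic $p$ was studied in \cite{Partsch}. Our torsors lift formally because their obstructions lie in the second cohomology of a curve. Over $\mathbb{C}$ the algebraic twists are dense among all twists. In our setting the twists of the closed fibre move in an additive group, as in Artin's families of supersingular K3 surfaces \cite{ArtinK3}, so they form an infinite-dimensional $\FF_p$-vector space. The algebraic twists of a given lift are governed by a lattice of finite rank, and they account for only finitely many of these.

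The difficulty is that the lift of the Jacobian can vary, so that finiteness for each lift is not enough. For threefolds we overcome this with a bound on the rank that holds for all lifts (Proposition \ref{prop:rank}). For surfaces we classify the lifts of the Jacobian (Proposition \ref{prop:rigid}). We then compute the reduction of the lattice from the singular fibres, and find that it does not depend on the lift (Lemma \ref{lem:local}).

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. We write $R$ for a complete discrete valuation ring of characteristic zero whose residue field is an algebraically closed extension $\kappa$ of $k$. Its uniformizer is $\pi$, its fraction field is $K$, and $R_n=R/\pi^{n+1}$. A subscript $n$ on an object over $R$ denotes its reduction to $R_n$.

\begin{definition}\label{def:lifts}
Let $X$ be a proper $k$-scheme. A \emph{formal lift} of $X$ over $R$ is a compatible system $(X_n)$ of flat $R_n$-schemes with $X_0=X\otimes_k\kappa$. An \emph{algebraic lift} is a flat proper algebraic space over $R$ with closed fibre $X\otimes_k\kappa$.
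\end{definition}

A lift over any Noetherian local domain of characteristic zero gives one over some $R$ by base change. The hypotheses of our non-existence results are preserved when $k$ is replaced by $\kappa$, so in the proofs we take $\kappa=k$. We also use that an algebraic space which is a nilpotent thickening of a scheme is a scheme.

Line bundles and torsors on $(X_n)$ are compatible systems of such objects, as in \cite[\S 2]{KM}. The $X_n$ have a common \'etale site. For a compatible system $(G_n)$ of smooth commutative group schemes there are exact sequences
\begin{equation}\label{eq:lie}
0\to \Lie G_0\to G_{n+1}\to G_n\to 0.
\end{equation}
In particular, if $X$ is a curve then every $G_0$-torsor extends to a torsor on $(X_n)$.

The following lemma is a variant of the blowing down of deformations in \cite{BurnsWahl}.

\begin{lemma}\label{lem:push}
Let $f\colon Y\to Z$ be a morphism of proper $k$-schemes with $f_*\cO_Y=\cO_Z$ and $\Hom(\Omega_Z,R^1f_*\cO_Y)=0$. If $(Y_n)$ is a formal lift of $Y$, then the sheaves $f_*\cO_{Y_n}$ define a formal lift $(Z_n)$ of $Z$. The morphisms $Y_n\to Z_n$ are flat, or isomorphisms, over any open set where $f$ is.
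\end{lemma}

\begin{proof}
Suppose $Z_n$ is a flat lift of $Z$, and push forward the sequence
\[0\to\cO_Y\xrightarrow{\pi^{n+1}}\cO_{Y_{n+1}}\to\cO_{Y_n}\to0.\]
Computing with \v{C}ech cocycles shows that the boundary map $\cO_{Z_n}\to R^1f_*\cO_Y$ is an $R$-linear derivation. Its target is killed by $\pi$, so it factors through a $k$-derivation of $\cO_Z$, and hence vanishes. Thus $f_*\cO_{Y_{n+1}}$ is an extension of $\cO_{Z_n}$ by $\pi^{n+1}\cO_Z$, and it defines a flat lift over $R_{n+1}$. The last assertion follows from the fibrewise criteria.
\end{proof}

\begin{proposition}\label{prop:degree}
Let $X$ be a smooth projective variety and $f\colon X\to S$ a surjection whose general fibre is an integral curve. Let $\rho\colon Y\to X$ be a birational morphism from a smooth proper variety. If $Y$ has an algebraic lift, then $X$ has a formal lift carrying a line bundle of positive degree on the general fibre of $f$.
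\end{proposition}

\begin{proof}
An algebraic lift $\cY$ is regular and separated. The generic point of $Y$ has codimension one in $\cY$, so it has an affine open neighbourhood $U$ \cite[Tag 0ADD]{Stacks}. The complement of $U$ is the support of an effective Cartier divisor $D$.

The locus in $X$ over which $\rho$ is not an isomorphism has codimension at least two, so it misses a general fibre $F$ of $f$. We may therefore regard $F$ as a curve in $Y$. It meets $U$, and being proper it is not contained in $U$. Hence $D\cdot F>0$.

A proper birational morphism of smooth $k$-varieties has $R^1\rho_*\cO_Y=0$ \cite{CR}. So Lemma \ref{lem:push} gives a formal lift $(X_n)$ and morphisms $\rho_n\colon \cY_n\to X_n$. These are proper morphisms of smooth $R_n$-schemes. The complexes $R\rho_{n*}\cO(D)$ are therefore perfect and compatible with reduction. Their determinants form a line bundle on $(X_n)$ of degree $D\cdot F$ on $F$.
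\end{proof}

We recall some standard facts on curves of genus one (see \cite[II.2.7]{DR} and \cite[\S 8]{AK}). Let $f\colon V\to S$ be flat and proper, with geometrically integral fibres of arithmetic genus one. Then $G=\Pic^0_{V/S}$ is the smooth locus of a Weierstrass cubic $J\to S$, which we call the \emph{Jacobian} of $V$. The group $G$ acts on $J$, and $\Lie G=R^1f_*\cO_V$. The smooth locus of $V$ is the $G$-torsor $T=\Pic^1_{V/S}$, and $V=T\times^GJ$. Conversely, the twist of a Weierstrass cubic $J$ by a torsor under its smooth locus has Jacobian $J$. Finally, $\Pic^m_{V/S}$ is the $m$th multiple of $T$. Thus a line bundle of degree $m$ on the fibres trivializes the $m$th multiple of $T$.

We also need simultaneous resolution in the following form.

\begin{theorem}[Artin \cite{ArtinRes}]\label{thm:artin}
Let $\mathcal{V}$ be a flat proper algebraic space over $R$. Suppose its generic fibre is a smooth surface and its closed fibre has only rational double points. After a finite extension of $R$, there is a smooth proper algebraic space over $R$ with a morphism to $\mathcal{V}$ that is the minimal resolution on each fibre.
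\end{theorem}

\section{Extending from a subvariety}\label{sec:extend}

In this section $V$ is a smooth projective variety and $Z\subset V$ is a smooth closed subvariety with ideal sheaf $I$. We give conditions under which formal lifts of $Z$, and torsors on them, extend to $V$. The first lemma is a form of Horikawa's costability theorem \cite{Horikawa}.

\begin{lemma}\label{lem:costable}
If $H^2(V,T_V\otimes I)=0$, then every formal lift of $Z$ embeds in a formal lift of $V$, compatibly with $Z\subset V$.
\end{lemma}

\begin{proof}
Given $Z_n\subset V_n$ and $Z_{n+1}$, we look for a lift $V_{n+1}$ of $V_n$ together with an extension $Z_{n+1}\to V_{n+1}$ of the embedding. Over an affine open set a solution exists by smoothness. It is unique up to isomorphism, because two embeddings differ by a section of $T_V|_Z$, and this extends to a vector field. The automorphisms of a solution form the sheaf $T_V\otimes I$. So the obstruction to a global solution lies in $H^2(V,T_V\otimes I)$.
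\end{proof}

\begin{lemma}\label{lem:torsors}
Suppose $H^1(V,I)=H^2(V,I)=0$, and let $(Z_n)\subset(V_n)$ be formal lifts. Let $G$ be a smooth commutative group scheme over $R$. Let $P$ be a $G$-torsor on $V$ and $(Q_n)$ a $G$-torsor on $(Z_n)$ with $Q_0=P|_Z$. Then there are compatible classes $\beta_n\in H^1(V_n,G)$ with $\beta_0=[P]$ and $\beta_n|_{Z_n}=[Q_n]$.

If $m$ kills $[P]$ and every $[Q_n]$, and $m'$ kills $G(Z)/G(V)$, then $mm'\beta_n=0$ for all $n$.
\end{lemma}

\begin{proof}
On the \'etale site of $V$, define $F_n$ by the exact sequence
\[0\to F_n\to G_{Z_n}\oplus G_V\to G_Z\to0.\]
By \eqref{eq:lie} and induction on $n$, the map $G_{V_n}\to F_n$ is surjective, and its kernel is a successive extension of copies of $I\otimes_k\Lie G_0$. Therefore $H^1(V_n,G)=H^1(V,F_n)$. The torsors $Q_n$ and $P$, glued along $Z$, define compatible $F_n$-torsors, and we let $\beta_n$ be their classes. Under the last hypothesis $m\beta_n$ vanishes on $Z_n$ and on $V$. By the long exact sequence it comes from $G(Z)/G(V)$.
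\end{proof}

\section{Threefolds in every characteristic}\label{sec:threefolds}

We first bound the torsion classes on a formal lift of an elliptic curve. The passage to the limit in the Kummer sequence is analogous to the arguments for $\mathbb{G}_m$ in \cite[\S\S 7--8]{KM}.

\begin{proposition}\label{prop:rank}
Let $\cE$ and $\cE'$ be elliptic curves over $R$. For every $m\geq1$, the $m$-torsion subgroup of $\varprojlim H^1(\cE_n,\cE')$ is generated by four elements.
\end{proposition}

\begin{proof}
For a finite flat commutative group scheme $H$ over $R_n$, the classes in $H^1_{\mathrm{fppf}}(\cE_n,H)$ that are trivial along the origin form the group $\Hom(H^\vee,\Pic_{\cE_n/R_n})$ \cite[Prop.\ 6.2.1]{Raynaud}. We take $H=\cE'_n[m]$, which is its own Cartier dual. Since $H^1(R_n,\cE')=0$, the Kummer sequence gives
\begin{equation}\label{eq:kummer}
0\to\Hom(\cE_n,\cE'_n)/m\to\Hom(\cE'_n[m],\cE_n[m])\to H^1(\cE_n,\cE')[m]\to0.
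\end{equation}
The groups on the left are finite. They form a Mittag-Leffler system, so the sequence stays exact in the limit. The limit of the middle terms is $\Hom_R(\cE'[m],\cE[m])$. Passing to geometric points of the generic fibre embeds this group in $(\ZZ/m)^4$.
\end{proof}

Now fix a supersingular elliptic curve $E$ over $k$. The group scheme $\alpha_p$ is both a subgroup and a quotient of $E[p]$, so $\Hom(E[p],E[p])$ contains $\End(\alpha_p)=k$. By \eqref{eq:kummer} with $n=0$, the group $H^1(E,E)[p]$ is infinite. Choose $\FF_p$-linearly independent classes
\[\gamma_1,\dots,\gamma_5\in H^1(E,E)[p].\]
By \eqref{eq:kummer} they remain independent over any algebraically closed extension of $k$. Put $B=E^5$ and $\gamma=\sum_i\mathrm{pr}_i^*\gamma_i\in H^1(B,E)$.

We next cut out a surface in $B$ that remembers the product structure. Identify $B$ with its dual by the product polarization. Let $\varepsilon_{ij}$ be the matrix units in $M_5(\ZZ)$, and set
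\[A=\sum_{j=1}^4(\varepsilon_{j,j+1}+\varepsilon_{j+1,j}),\qquad Q_1=1,\qquad Q_2=1+\varepsilon_{11},\qquad Q_3=3+A.\]
The $Q_i$ are symmetric and positive definite. Each is the polarization defined by an ample line bundle $L_i$, which we take to be a tensor product of powers of the pullbacks of $\cO_E(0)$ along the maps $\mathrm{pr}_a$ and $\mathrm{pr}_a+\mathrm{pr}_b$.

Starting from $Z_0=B$, choose smooth divisors $Z_i\subset Z_{i-1}$ cut out by sections of $L_i^{m_i}$ on $B$, for $i=1,2,3$. We take $m_i$ prime to $p$ and so large that
\begin{equation}\label{eq:vanish}
H^j(Z_{i-1},L_i^{-m_i})=H^j(Z_{i-1},T_{Z_{i-1}}\otimes L_i^{-m_i})=0\qquad(j\leq2).
\end{equation}
This is possible by Bertini's theorem, Serre duality and Serre vanishing, since $\dim Z_{i-1}\geq3$. By \eqref{eq:vanish}, the ideal sheaf of each $Z_i$ in $B$ has no cohomology in degrees at most two. Put $S=Z_3$.

\begin{lemma}\label{lem:S}
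The surface $S$ is connected, $H^0(S,T_S)=0$, and $E(S)/E(B)$ is finite.
\end{lemma}

\begin{proof}
The map $H^j(B,\cO_B)\to H^j(S,\cO_S)$ is bijective for $j\leq1$, so $S$ is connected. A nonzero vector field on $S$ is a section of the trivial bundle $T_B|_S$, so it has no zeros and forces $c_2(S)=0$. But if $D_i$ is the class of $L_i^{m_i}$, then $c_2(S)=\sum_{i\leq j}D_i\cdot D_j\cdot S>0$.

The map $\Pic^0_B\to\Pic^0_S$ is bijective on tangent spaces. It is therefore an isogeny of abelian varieties, and so is its dual $\Alb(S)\to B$. Hence $\Hom(B,E)$ has finite index in $\Hom(\Alb(S),E)$.
\end{proof}

\begin{proposition}\label{prop:product}
Every formal lift of $S$ over $R$ embeds in the completion of $\cE^5$, compatibly with $S\subset E^5$, for some elliptic curve $\cE$ over $R$ lifting $E$.
\end{proposition}

\begin{proof}
Three applications of Lemma \ref{lem:costable} give nested formal lifts of $S\subset Z_2\subset Z_1\subset B$. By flatness the lift of $Z_i$ is a Cartier divisor in the lift of $Z_{i-1}$. So $L_i^{m_i}$ extends to the lift of $Z_{i-1}$, and by Lemma \ref{lem:torsors} for $\mathbb{G}_m$ it extends to the lift of $B$. This lift is therefore the completion of a smooth projective $R$-scheme $\cB$, and the $L_i^{m_i}$ extend to $\cB$ \cite[5.4.5, 5.1.6]{EGA}. After we lift the origin, $\cB$ is an abelian scheme \cite[Thm.\ 6.14]{GIT}.

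We obtain isogenies $\cB\to\cB^\vee$ lifting $m_iQ_i$. The first has degree prime to $p$. Composing the others with a prime-to-$p$ multiple of its inverse shows that $\End(\cB)\subset\End(B)$ contains $mQ_2$ and $mQ_3$ for some $m$ prime to $p$. These endomorphisms kill the \'etale group scheme $\cB[m]$, so $Q_2$ and $Q_3$ lie in $\End(\cB)$.

Thus $\End(\cB)$ contains $\varepsilon_{11}$ and $A$. These generate $M_5(\ZZ)$, since $A\varepsilon_{11}=\varepsilon_{21}$, $A\varepsilon_{j1}=\varepsilon_{j-1,1}+\varepsilon_{j+1,1}$ for $2\leq j\leq4$, and likewise for the transposes. Hence $\cB=\cE^5$, where $\cE$ is the image of $\varepsilon_{11}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:three}]
Let $f\colon X\to S$ be the $E$-torsor with class $\gamma|_S$. Since $p\gamma=0$, multiplication by $p$ induces a finite morphism $X\to S\times E$. So $X$ is a smooth projective threefold.

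For (a), lift $E$ to an elliptic curve $\cE$ over $W(k)$. The $L_i$ extend to $\cE^5$ by their definition. The sections defining $S$ extend because $H^1(B,L_i^{m_i})=0$, and so $S$ lifts inside $\cE^5$. By \eqref{eq:lie} each $\gamma_i$ extends to an $\cE$-torsor on $(\cE_n)$. Pulling these back and adding them gives a formal lift $(X_n)$ of $X$. The obstruction to extending a line bundle from $X_n$ to $X_{n+1}$ is additive and takes values in an $\FF_p$-vector space. Hence the $p^n$th power of an ample bundle extends to $X_n$, and $X_n$ is projective.

For (b), suppose that $Y$ is smooth, proper and birational to $X$, and has an algebraic lift over $R$. Neither $S$ nor the fibres of $f$ contain rational curves, so $X$ contains none. The birational map $Y\dashrightarrow X$ is therefore a morphism \cite[VI.1.9]{Kollar}. By Proposition \ref{prop:degree} there is a formal lift $(X_n)$ with a line bundle of degree $m>0$ on the fibres of $f$.

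We have $R^1f_*\cO_X\cong\cO_S$ and $H^0(S,T_S)=0$. So Lemma \ref{lem:push} gives smooth morphisms $X_n\to S_n$ lifting $f$. The Jacobian of $X_n\to S_n$ is an elliptic curve lifting $S\times E$. A constant full level $\ell$ structure on $S\times E$, with $\ell\geq3$ prime to $p$, lifts uniquely to it. The resulting map from $S_n$ to the affine modular curve factors through $\Spec H^0(S_n,\cO)=\Spec R_n$. Hence there is an elliptic curve $\cE'$ over $R$, lifting $E$, such that $(X_n)$ is an $\cE'$-torsor on $(S_n)$. The line bundle shows that $m$ kills the class of every $X_n$.

Embed $(S_n)$ in $(\cE_n^5)$ by Proposition \ref{prop:product}. Lemmas \ref{lem:torsors} and \ref{lem:S} give a torsion element of $\varprojlim H^1(\cE_n^5,\cE')$ lifting $\gamma$. Restricting it to the five coordinate axes gives torsion elements of $\varprojlim H^1(\cE_n,\cE')$ lifting $\gamma_1,\dots,\gamma_5$. By Proposition \ref{prop:rank}, the group they generate has a set of four generators. This is impossible, because it surjects onto $(\ZZ/p)^5$.
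\end{proof}

\section{Quasi-elliptic surfaces}\label{sec:surfaces}

For the rest of the paper $p\in\{2,3\}$. We put $(q,d)=(3,1)$ if $p=3$, and $(q,d)=(4,2)$ if $p=2$.

\begin{definition}\label{def:J}
Let $M$ be a line bundle on a scheme $S$, with a trivialization $M^q\cong\cO_S$. For a local generator $e$ of $M$, write $u=e^q\in\cO_S^\times$. We define a Weierstrass cubic $J(S,M)\to S$ by the local equations
\[y^2=x^3+u^2\quad(p=3),\qquad\qquad y^2=x^3+ux\quad(p=2),\]
where replacing $e$ by $ce$ replaces $(x,y)$ by $(c^2x,c^3y)$.
\end{definition}

Set $s=x/y$. Set $w=u/y$ if $p=3$, and $w=u/(x^2+u)$ if $p=2$. These functions identify the complement of the locus $y=0$, respectively of the locus $y=x^2+u=0$, with the affine curve
\begin{equation}\label{eq:affine}
us^q=w-w^p.
\end{equation}
The zero section is $s=w=0$. Both $se$ and $w$ are independent of $e$, and we regard $s$ as a map to $M$. The group scheme $\mu_q$ acts on the pointed cubic by $(s,w)\mapsto(\zeta s,w)$. The cubic $J(S,M)$ is the twist of the cubic with $u=1$ by the $\mu_q$-torsor defined by $M$.

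If $p$ is nilpotent on $S$, then \eqref{eq:affine} is exactly the smooth locus $G$. If $p=0$ on $S$, then \eqref{eq:affine} is also a group under addition of the coordinates $(s,w)$. The two group laws agree. Indeed, it suffices to check this for $u=1$ over $\overline{\FF}_p$. There the curve is an affine line, which has only one group structure with a given origin. So in characteristic $p$ we have $\Lie G=M$ and an exact sequence of \'etale sheaves
\begin{equation}\label{eq:AS}
0\to\ZZ/p\to G\xrightarrow{\ s\ }M\to0.
\end{equation}

Now let $C$ be a smooth projective curve over $k$ of genus at least two. Let $M$ be a line bundle of exact order $q$, with a trivialization of $M^q$, and put $J=J(C,M)$. The forms $du/u$ glue to a regular differential $\omega$. It is nonzero, since otherwise each $u$ would be a $p$th power and $M^{q/p}$ would be trivial. Let $\Sigma$ be its set of zeros. \emph{We assume that every zero of $\omega$ has order $q-2$.} In terms of a uniformizer $t$ at $v\in\Sigma$, this says that
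\[u=u_0+u_2t^2+u_3t^3+\cdots,\qquad u_0\neq0,\quad u_{q-1}\neq0.\]

\begin{lemma}\label{lem:sing}
The surface $J$ has one singular point over each $v\in\Sigma$ and no others. Each is a rational double point with $2d$ exceptional curves.
\end{lemma}

\begin{proof}
By the Jacobian criterion, the singular points are the cusps of the fibres over the zeros of $du$. If $p=3$, the local equation is $y^2=(x+u_0^{2/3})^3+t^2\cdot(\text{unit})$, which has type $A_2$. If $p=2$, the substitution $x=x_1+u_0^{1/2}+u_2^{1/2}t$, $y=y_1+u_0^{1/4}x_1$ gives
\[y_1^2=x_1^3+u_2^{1/2}tx_1^2+u_0^{1/2}u_3t^3+(\text{terms of degree}\geq4\text{ in }x_1,t).\]
The cubic form has three distinct linear factors, so the type is $D_4$.
\end{proof}

For a $G$-torsor $T$ on $C$, let $\oX_T=T\times^GJ$, and let $X_T$ be its minimal resolution. The class of $T$ is killed by $p$ and $C$ has trivial Brauer group, so $\oX_T$ has a line bundle of degree $p$ on the fibres. Hence $\oX_T$ and $X_T$ are projective. The canonical bundle of $X_T$ is the pullback of $\Omega_C\otimes M^{-1}$. So $X_T$ is a minimal surface of Kodaira dimension one, and every smooth proper surface birational to it maps to it by a birational morphism.

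Let $\sigma(T)\in H^1(C,M)$ be the image of $[T]$ under $s$. Since $H^2(C,\ZZ/p)=0$, every element of $H^1(C,M)$ arises in this way.

\begin{definition}\label{def:Delta}
For $v\in\Sigma$, let $\Delta_v\subset M(v)/M$ be the group of principal parts $ce/t$, with $c\in k$, such that $ce/t=s(P)$ for some $P\in G(k((t)))$. Put $\Delta=\bigoplus_{v\in\Sigma}\Delta_v$, and let $\partial\colon\Delta\to H^1(C,M)$ be the coboundary map.
\end{definition}

By \eqref{eq:affine}, the condition is that $uc^q/t^q$ has the form $w-w^p$. Reducing its principal part to a multiple of $1/t$, we find that this is equivalent to
\begin{equation}\label{eq:Delta}
u_0^{1/3}c+u_2c^3=0\quad(p=3),\qquad u_0^{1/4}c+u_2^{1/2}c^2+u_3c^4=0\quad(p=2).
\end{equation}
These are separable additive equations of degree $p^d$. So $\Delta_v$ is an $\FF_p$-vector space of dimension $d$, and it does not change when $k$ is enlarged.

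\begin{theorem}\label{thm:criterion}
For every $G$-torsor $T$, the surface $X_T$ has a formal lift over a finite extension of $W(k)$. If $\partial\colon\Delta\to H^1(C,M)$ is injective, then the following conditions are equivalent.
\begin{itemize}
\item[(a)] The surface $X_T$ has an algebraic lift.
\item[(b)] Some smooth proper surface birational to $X_T$ has an algebraic lift.
\item[(c)] Some formal lift of $X_T$ carries a line bundle of nonzero degree on the fibres over $C$.
\item[(d)] The class $\sigma(T)$ lies in the finite group $\partial(\Delta)$.
\end{itemize}
\end{theorem}

\begin{proof}
Lift $C$ to a smooth projective curve $\cC$ over $W(k)$. The $q$-torsion of its Jacobian is finite and flat. So over a finite extension $R$, the bundle $M$ and the trivialization of $M^q$ lift to a line bundle $\cM$ and a trivialization of $\cM^q$. The cubic $\cJ=J(\cC,\cM)$ has smooth generic fibre over $R$. After enlarging $R$, Theorem \ref{thm:artin} gives a simultaneous resolution $\widetilde{\cJ}\to\cJ$.

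Let $\cG$ be the smooth locus of $\cJ\to\cC$. By \eqref{eq:lie}, $T$ extends to a $\cG$-torsor $(T_n)$ on $(\cC_n)$. Twisting $\cJ_n$ by $T_n$ gives a formal lift $(\oX_n)$ of $\oX_T$. For each $v\in\Sigma$, choose compatible sections of the $T_n$ over the henselizations of the $\cC_n$ at $v$. Over these henselizations they identify $\oX_n$ with $\cJ_n$. The morphism $\widetilde{\cJ}_n\to\cJ_n$ is an isomorphism away from $\Sigma$. We may therefore glue its restrictions over the henselizations to the restriction of $\oX_n$ over $C\setminus\Sigma$. The result is a compatible system of flat algebraic spaces over the $R_n$ with closed fibre $X_T$. This is the required formal lift.

The implication (a)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(c) follows from Proposition \ref{prop:degree}. We prove (c)$\Rightarrow$(d) in Section \ref{sec:obstruction}.

Suppose (d) holds. The points $P$ in Definition \ref{def:Delta} solve Artin--Schreier equations, so they are defined over the fraction fields of the henselizations. Use them to glue the trivial torsor on $C\setminus\Sigma$ to the trivial torsors on the henselizations. For a suitable choice this gives a generically trivial torsor $T'$ with $\sigma(T')=\sigma(T)$. By \eqref{eq:AS}, $T''=T-T'$ is induced from a $\ZZ/p$-torsor. The minimal surfaces $X_T$ and $X_{T''}$ are birational, hence isomorphic.

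The section $(s,w)=(0,1)$ of $\cJ$ has order $p$: it is a flex if $p=3$, and it is the point $x=y=0$ if $p=2$. So $\ZZ/p\subset G$ lifts to a subgroup of $\cG$. The $\ZZ/p$-torsor is finite \'etale, so it lifts to $\cC$. Twisting $\cJ$ by it gives an algebraic lift of $\oX_{T''}$ with smooth generic fibre. Now (a) follows from Theorem \ref{thm:artin}.
\end{proof}

\section{Lifts of the Jacobian}\label{sec:jacobian}

We show here that every lift of $J$ has the form described in Definition \ref{def:J}. We then lift the homomorphism $s$.

\begin{proposition}\label{prop:rigid}
Let $\cC$ be a smooth projective curve over $R$ lifting $C$, and let $\cJ\to\cC$ be a Weierstrass cubic lifting $J$. After a finite extension of $R$, there are a lift $\cM$ of $M$, a lift of the trivialization of $M^q$, and an isomorphism $\cJ\cong J(\cC,\cM)$ that is the identity on $J$.
\end{proposition}

\begin{proof}
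Let $\cM$ be the Lie algebra of the smooth locus of $\cJ$. Over $\cC_K$ the cubic has an equation $y^2=x^3+a_4x+a_6$ with $a_i\in H^0(\cC_K,\cM^{-i})$. If $p=3$, then $M^{-4}$ is nontrivial of degree zero, so $a_4=0$ by semicontinuity. If $p=2$, the same argument gives $a_6=0$.

Let $\cO_\xi$ be the local ring of $\cC$ at the generic point of $C$. The generic fibre of $J\to C$ is regular by Lemma \ref{lem:sing}. So any Weierstrass cubic lifting $J$ is regular over $\cO_\xi$. In particular the generic fibre of $\cJ\to\cC$ is not $y^2=x^3$, and the remaining coefficient is nonzero. It trivializes the degree zero bundle $\cM^6$ if $p=3$, or $\cM^4$ if $p=2$, over $\cC_K$. Since the closed fibre of $\cC$ is integral, this bundle is trivial on $\cC$. If $p=3$, then $\cM^3$ is $2$-torsion and trivial on $C$, so it too is trivial. In both cases we can lift the trivialization of $M^q$ to one of $\cM^q$.

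The nonzero coefficients of $\cJ$ and $J(\cC,\cM)$ now differ by a constant in $K^\times$. After a finite extension of $R$, the two pointed cubics are isomorphic over $\cC_K$. Over $\cO_\xi$ both are regular with integral closed fibre, so both are the minimal regular model \cite[\S 9.3]{Liu}. Hence the isomorphism extends over $\cO_\xi$. It is given locally by a change of Weierstrass coordinates whose coefficients are regular in codimension one. As $\cC$ is normal, it extends over $\cC$.

It remains to see that the induced automorphism of $J$ is $\pm1$, so that it can be lifted and cancelled. It has the form
\[(x,y)\mapsto(c^2x+r_2,\ c^3y+r_1x+r_3),\qquad c\in k^\times,\quad r_i\in H^0(C,M^{-i}).\]
Here $r_1=r_2=0$, since $M$ and $M^2$ are nontrivial. Also $r_3=0$: if $p=2$ this is because $M^3$ is nontrivial, and if $p=3$ it is because the equation has no term linear in $y$. The equation then gives $c^6=1$ if $p=3$, and $c^4=1$ if $p=2$. Hence $c=\pm1$.
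\end{proof}

\begin{lemma}\label{lem:log}
Let $\cG$ be the smooth locus of $J(\cC,\cM)\to\cC$. There are compatible $\mu_q$-equivariant homomorphisms $\lambda_n\colon\cG_n\to\cM_n$ with $\lambda_0=s$.
\end{lemma}

\begin{proof}
By twisting, it suffices to treat the cubic with $u=1$ over $\ZZ_p$. The $p$-adic completion of its smooth locus has coordinate ring
\[A=\ZZ_p\langle s,w\rangle/(s^q-w+w^p).\]
Let $P$ be the tautological $A$-point. The closed fibre of the smooth locus is killed by $p$. So $pP$ is a point of the formal group, with parameter $s(pP)\in pA$. The logarithm of the formal group has the form $\sum_{j\geq1} a_js^j/j$ with $a_j\in\ZZ_p$, so it converges on $pA$ and maps it to itself. Define
\[\lambda=p^{-1}\log s(pP)\in A.\]
This function is additive and has weight one for $\mu_q$. Its differential is the invariant form that equals $ds$ at the origin.

The weight one part of $A/p$ is $s\FF_p[w]$, so $\lambda\equiv sh(w)$ modulo $p$ for some polynomial $h$. Modulo $p$ we have $dw=0$, and $ds$ is invariant by \eqref{eq:AS}. Hence $h(w)\,ds=ds$, and $h=1$.
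\end{proof}

\section{The obstruction to algebraization}\label{sec:obstruction}

We now prove the implication (c)$\Rightarrow$(d) of Theorem \ref{thm:criterion}. Let $(X_n)$ be a formal lift of $X_T$, and let $(N_n)$ be a line bundle on it of degree $m\neq0$ on the fibres.

Lemma \ref{lem:push} applies to $X_T\to\oX_T$, because the singularities are rational. It also applies to $\oX_T\to C$, because $H^0(C,T_C\otimes M)=0$. We obtain compatible morphisms
\[X_n\to\oX_n\to C_n.\]
The first is an isomorphism away from $\Sigma$, and the second is flat. The curves $C_n$ and the Jacobians of $\oX_n\to C_n$ have compatible ample line bundles. So they algebraize to a Weierstrass cubic $\cJ\to\cC$. After enlarging $R$, we may assume by Proposition \ref{prop:rigid} that $\cJ=J(\cC,\cM)$, and that $R$ contains a primitive $q$th root of unity $\zeta$.

The smooth loci of the $\oX_n\to C_n$ form a $\cG$-torsor $(T_n)$ lifting $T$. Applying Lemma \ref{lem:log} gives a class
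\[\widetilde\sigma=(\lambda_n[T_n])\in H:=\varprojlim H^1(C_n,\cM_n)=H^1(\cC,\cM).\]
Since $H^0(C,M)=0$, the $R$-module $H$ is torsion-free, with $H/\pi H=H^1(C,M)$. The reduction of $\widetilde\sigma$ is $\sigma(T)$.

\begin{lemma}\label{lem:independent}
Elements of a torsion-free $R$-module whose reductions modulo $\pi$ are linearly independent over $\FF_p$ are linearly independent over $\ZZ[\zeta]$.
\end{lemma}

\begin{proof}
The element $1-\zeta$ lies in $\pi R$, and $\ZZ[\zeta]/(1-\zeta)=\FF_p$. Divide a nontrivial relation by the largest power of $1-\zeta$ that divides all of its coefficients, and reduce modulo $\pi$.
\end{proof}

Fix $v\in\Sigma$, and write $R[[t]]$ for the complete local ring of $\cC$ at $v$. Let $A$ be its localization at the prime $(\pi)$, so that $A/\pi^{n+1}=R_n((t))$. The module of principal parts
\[H_v=\varprojlim\ \cM\otimes\bigl(R_n((t))/R_n[[t]]\bigr)\]
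is torsion-free over $R$. Its reduction modulo $\pi$ contains $\Delta_v$, and there is a coboundary map $\partial\colon H_v\to H$. Taking principal parts of the $\lambda_n$ gives a homomorphism $\cG(A)\to H_v$. Let $\Lambda_v$ be its image. It is a $\ZZ[\zeta]$-submodule, because the $\lambda_n$ are equivariant.

Choose compatible sections of the $T_n$ over $R_n[[t]]$. These identify $\oX_n$ with $\cJ$ over $R_n[[t]]$. The base change of $X_T$ to $k[[t]]$ is a projective relative curve, so it has $H^2(\cO)=0$, and an ample bundle extends to all its thickenings. By \cite[5.4.5, 5.4.1, 5.1.6]{EGA}, the schemes $X_n\times_{C_n}\Spec R_n[[t]]$ algebraize to a flat projective $R[[t]]$-scheme $\cX_v$ with a morphism to $\cJ$. Line bundles on them algebraize as well. The scheme $\cX_v$ is regular, since it is regular modulo $\pi$. Its morphism to $\cJ$ is an isomorphism over $A$, since this holds modulo every power of $\pi$.

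Given a line bundle on $\cX_v$, restrict it over $A$ and twist it to degree zero by a multiple of the zero section. This gives a point of $\cG(A)$, and hence a homomorphism
\[\psi_v\colon\Pic(\cX_v)\to\Lambda_v.\]
It is surjective, because the closure in $\cX_v$ of a point of $\cG(A)$ is a Cartier divisor.

\begin{lemma}\label{lem:local}
There are $d$ elements of $\Lambda_v$ that reduce to a basis of $\Delta_v$. They generate a $\ZZ[\zeta]$-submodule of finite index in $\Lambda_v$.
\end{lemma}

\begin{proof}
A point of $G(k((t)))$ extends to a section of $X_T$ over $k[[t]]$. Since $X_T$ is regular, this section lies in the smooth locus of $X_T\to C$. It therefore lifts to a section of $\cX_v$ over $R[[t]]$, which gives a point of $\cG(A)$. As $\lambda_0=s$, every element of $\Delta_v$ lifts to $\Lambda_v$. By Lemma \ref{lem:independent}, lifts of a basis generate a free $\ZZ[\zeta]$-module of rank $d$. Its rank over $\ZZ$ is $2d$.

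It remains to show that $\Lambda_v$ is generated by $2d$ elements over $\ZZ$. Taking degrees on the exceptional curves gives a map $\Pic(\cX_v)\to\ZZ^{2d}$, and it suffices to show that $\psi_v$ vanishes on its kernel. Let $L$ be in that kernel. The singularity is rational, so $L_0$ is trivial over the members of an affine open cover of $J\times_C\Spec k[[t]]$ \cite[Thm.\ 12.1]{Lipman}. The resolution has $R^1\cO=0$, so these trivializations lift to each $L_n$. Hence $L_n$ is the pullback of a line bundle on $\cJ\times_{\cC}\Spec R_n[[t]]$. The corresponding point of $\cG(R_n((t)))$ then lies in $\cG(R_n[[t]])$, and its image under $\lambda_n$ has no principal part. Thus $\psi_v(L)=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:criterion}]
Let $N_v\in\Pic(\cX_v)$ be the algebraization of $(N_n)$. Over $C\setminus\Sigma$, the line bundle $N_n$ gives a section of the $m$th multiple of $T_n$. Over $R_n[[t]]$ this multiple has a second section, namely $m$ times the chosen section of $T_n$. Over $R_n((t))$ the two differ by the reduction of the point of $\cG(A)$ attached to $N_v$. Pushing out along $\lambda_n$ and passing to the limit, we get
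\[m\widetilde\sigma=\pm\sum_{v\in\Sigma}\partial\psi_v(N_v)\quad\text{in }H.\]

Let $\widetilde\delta_1,\dots,\widetilde\delta_r$ be the elements given by Lemma \ref{lem:local}, for all $v\in\Sigma$ together. Their reductions $\delta_1,\dots,\delta_r$ form a basis of $\Delta$. By that lemma, a nonzero integer multiple of $\widetilde\sigma$ is a $\ZZ[\zeta]$-linear combination of the $\partial\widetilde\delta_j$. By Lemma \ref{lem:independent}, the classes $\sigma(T),\partial\delta_1,\dots,\partial\delta_r$ are linearly dependent over $\FF_p$. The $\partial\delta_j$ are independent, because $\partial$ is injective on $\Delta$. Hence $\sigma(T)\in\partial(\Delta)$.
\end{proof}

\section{Examples}\label{sec:examples}

We finish by exhibiting pairs $(C,M)$ to which Theorem \ref{thm:criterion} applies. In both examples $C$ has genus two, so $H^1(C,M)$ is one-dimensional.

\begin{example}\label{ex:three}
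Let $p=3$, and let $C$ be the curve $z^2=t^6+t^4+1$. Let $i\in\FF_9$ be a square root of $-1$, and let $\infty_\pm$ be the two points at infinity. Since $(z-t^2)(z+t^2)=(t^2+1)^3$, the function $h=z-t^2$ has divisor $3D$, where
\[D=(i,-1)+(-i,-1)-\infty_+-\infty_-.\]
Put $M=\cO_C(D)$, and trivialize $M^3$ by multiplication by $h$. Then $\omega=dh/h=t\,dt/z$. This is nonzero, so $M$ has order three. It has simple zeros at $v_\pm=(0,\pm1)$.

At $v_\pm$ we may take $e=1$, so that $u=h=\pm1-t^2+O(t^4)$. By \eqref{eq:Delta},
\[\Delta_{v_+}=\FF_3\cdot t^{-1},\qquad\Delta_{v_-}=\FF_3\cdot it^{-1}.\]
The form $\theta=(t^2+1)\,dt/z$ spans $H^0(C,\Omega_C\otimes M^{-1})$, and pairing with it identifies $H^1(C,M)$ with $k$. The residue of $ct^{-1}\theta$ at $v_\pm$ is $\pm c$. So $\partial$ maps $\Delta$ isomorphically onto $\FF_9$. Thus $X_T$ has an algebraic lift if and only if $\sigma(T)\in\FF_9$.
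\end{example}

\begin{example}\label{ex:two}
Let $p=2$, let $C$ be any ordinary curve of genus two, and let $M$ be any line bundle of order four. The derivative of an element of $k[[t]]$ is a square, so the zeros of $\omega$ have even order. Hence $\omega$ has a single double zero $v$, and $2v$ is a canonical divisor.

The map $\partial$ is injective if $H^0(C,M(v))=0$. Suppose instead that $M\cong\cO_C(a-v)$ for a point $a$. The hyperelliptic involution $\iota$ acts as $-1$ on $\Pic^0(C)$, so it fixes $M^2$. This gives $2a\sim2\iota(a)$. Then either $a=\iota(a)$ or the divisor $2a$ moves, and in both cases $2a$ is canonical. So $M^2$ is trivial, a contradiction. Therefore $X_T$ has an algebraic lift for exactly four values of $\sigma(T)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{main:two}]
Take $(C,M)$ over $\overline{\FF}_p$ as in Example \ref{ex:three} or Example \ref{ex:two}. The group $H^1(C,M)$ is infinite and $\partial(\Delta)$ is finite. So there is a torsor $T$ with $\sigma(T)\notin\partial(\Delta)$. By Theorem \ref{thm:criterion}, the surface $X_T$ has the required properties.
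\end{proof}

Quasi-elliptic fibrations exist only in characteristics $2$ and $3$, so our construction of surfaces does not extend to other primes.

\begin{question}\label{q:five}
If $p\geq5$, does every smooth projective surface with a formal lift have an algebraic lift, in the sense of Definition \ref{def:lifts}?
\end{question}

\end{document}
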